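\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Nm}{\mathrm{N}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
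\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Van der Waerden's conjecture over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, over every number field, van der Waerden's conjecture on the number of monic polynomials of bounded height whose Galois group is not $S_n$. For the weighted height we also determine exactly when $100\%$ of these polynomials are reducible. As an application, we find the order of magnitude of the number of odd hyperelliptic curves with non-maximal Galois action on $2$-torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Galois groups of random polynomials}
By Hilbert's irreducibility theorem, $100\%$ of monic integer polynomials of degree $n$ have Galois group $S_n$. In 1936 van der Waerden \cite{vdW} conjectured that for $n\geq 3$ there are only $O(B^{n-1})$ exceptions with coefficients in $[-B,B]$. Gallagher \cite{Gal} obtained the bound $O(B^{n-1/2}\log B)$ from the large sieve, and Chow--Dietmann \cite{CD} settled the cases $n\leq 4$. The conjecture was finally proved by Bhargava \cite{Bha}, whose paper has a detailed history. His method has since been applied to other families over $\Q$, see for example \cite{ABO,OD}.

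Much less is known over a general number field $k$. Let $d=[k:\Q]$. For an algebraic number $a$, let $\|a\|$ be the largest absolute value of a conjugate of $a$ over $\Q$, and put
\[
\O_k(B)=\{a\in\O_k:\|a\|^d\leq B\}.
\]
This set has $\asymp B$ elements when $B\geq1$. Let
\[
\cP(B)=\{x^n+a_1x^{n-1}+\dots+a_n: a_i\in\O_k(B)\text{ for all }i\}.
\]
We write $G_f$ for the Galois group of $f$ over $k$. Cohen's quantitative form of Hilbert's theorem \cite{Coh} shows that $G_f\neq S_n$ for $O(B^{n-1/2}\log B)$ elements of $\cP(B)$. Recently Viglino \cite{Vig} used the determinant method to obtain the exponent $n-1+1/[S_n:G]$ for polynomials with a prescribed group $G$. For $G=A_n$, and hence for the total count, the exponent in \cite{Vig} is still $n-1/2$. Our first result gives the true order of magnitude.

\begin{theorem}\label{thm:box}
Let $k$ be a number field and $n\geq 3$. Then
\[
\#\{f\in\cP(B):G_f\neq S_n\}\asymp B^{n-1}.
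\]
\end{theorem}

\subsection{The strong form for the weighted height}
The \emph{strong form} of the conjecture asserts that $100\%$ of the polynomials with $G_f\neq S_n$ are reducible. For $\cP(B)$ over $\Q$, see \cite{CD} and the recent preprint of Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman \cite{ACD}. We do not prove the strong form for $\cP(B)$. However, we resolve it completely for the other standard ordering of polynomials, by the size of their roots. Here one counts in the lopsided box
\[
\cW(B)=\{x^n+a_1x^{n-1}+\dots+a_n: a_i\in\O_k(B^i)\text{ for all }i\},
\]
which has $\asymp B^{n(n+1)/2}$ elements.

\begin{theorem}\label{thm:weighted}
Let $k$ be a number field of degree $d$, let $n\geq 3$ and put $\rho=\frac{n(n-1)}{2}+1$. Then
\[
\#\{f\in\cW(B):G_f\neq S_n\}\asymp B^{\rho}.
\]
Moreover, the following hold.
\begin{enumerate}
\item Suppose that $n\geq5$, or that $n=3$ and $\sqrt{-3}\notin k$. Then all but $O(B^{\rho-1/2+\eps})$ of these polynomials have a root in $k$, and there is $c_{k,n}>0$ such that
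\[
\#\{f\in\cW(B):G_f\neq S_n\}=c_{k,n}B^\rho+O\big(B^{\rho-1/2+\eps}+B^{\rho-1/d}\big).
\]
\item Suppose that $n=4$, or that $n=3$ and $\sqrt{-3}\in k$. Then $\gg B^\rho$ of these polynomials are irreducible, so the strong form fails.
\end{enumerate}
\end{theorem}

\begin{remark}
Arbitrary thin sets in lopsided boxes were studied by Landesman--Lemke Oliver--Thorne \cite[Appendix~A]{LLT} and by Chan--Loughran--Rome \cite[Thm.~1.1]{CLR}. The latter bound saves half of the smallest weight in the exponent. In Theorem~\ref{thm:weighted} the saving is $n-1$, the second largest weight.
\end{remark}

Schmidt \cite{Sch} used the box $\cW(B)$ to show that $k$ has $O(D^{(n+2)/4})$ extensions of degree $n$ whose discriminant has norm at most $D$. The idea of improving on this when the Galois group is small appears in Larson--Rolen \cite{LR}, and Bhargava \cite{Bha} obtained the exponent $n/4+\eps$ for $A_n$-extensions of $\Q$. Our method gives the following.

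\begin{corollary}\label{cor:fields}
Let $n\geq4$. The number of extensions of $k$ of degree $n$ whose Galois group is a primitive proper subgroup of $S_n$, and whose discriminant has norm at most $D$, is
\[
\ll D^{\frac n4-\frac{1}{4n-4}+\eps}.
\]
\end{corollary}

Far stronger bounds are known for large $n$, see \cite{LT2}. We need the corollary because it covers the small degrees over every number field.

\subsection{Application to hyperelliptic curves}
An odd hyperelliptic curve of genus $g$ over $k$ has an equation
\[
y^2=f(x)=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1}.
\]
It corresponds to the point $(a_2,\dots,a_{2g+1})$ of the weighted projective stack $\P(4,6,\dots,4g+2)$, and we order curves by the height of this point (see \S\ref{sec:curves}). There are $\asymp B^{4g^2+6g}$ curves of height at most $B$. The Galois group of $k$ acts on the $2$-torsion of the Jacobian with image $G_f\subseteq S_{2g+1}$. The thin set bound of \cite[Thm.~1.1]{CLR} shows that this image is a proper subgroup for $O(B^{4g^2+6g-2}\log B)$ curves.

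\begin{theorem}\label{thm:curves}
Let $k$ be a number field and $g\geq 2$. The number of odd hyperelliptic curves of genus $g$ over $k$, of height at most $B$, whose mod $2$ Galois image is not $S_{2g+1}$ is $\asymp B^{4g^2+2g}$. All but $O(B^{4g^2+2g-1+\eps})$ of them have a second rational Weierstrass point.
\end{theorem}

\subsection{Conventions}
Throughout, $n\geq3$ and $\rho=\frac{n(n-1)}2+1$. Implied constants may depend on $k$, $n$ and $\eps$, and lower bounds are asserted for large $B$. The letter $c$ denotes a positive constant with the same dependence. Both $c$ and $\eps>0$ may change from line to line. We write $\Nm\fa$ for the norm of a fractional ideal of $k$, and $D_K$ for the norm of the discriminant of $K/k$. Extensions are counted up to $k$-isomorphism. We freely use the divisor bound $c^{\omega(\fa)}\ll(\Nm\fa)^\eps$, where $\omega(\fa)$ is the number of primes dividing $\fa$.

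\subsection{Structure of the paper}
In \S\ref{sec:prelim} we collect lattice point estimates and facts on ramification. The use of ramified primes and of the double discriminant is taken from Bhargava \cite{Bha}, and goes back in part to Ekedahl's sieve \cite{Eke}. Our main technical result is Theorem~\ref{thm:sieve} in \S\ref{sec:sieve}. To prove it we apply the large sieve to the longest side of $\cW(B)$, inside the arithmetic progression imposed by the ramified primes, so that the two savings multiply. In \S\ref{sec:weighted} we apply this bound at the scale of the smallest generator of each field, and deduce Theorem~\ref{thm:weighted} and Corollary~\ref{cor:fields}. In \S\ref{sec:box} we prove Theorem~\ref{thm:box}, following Bhargava's division into three cases. There Corollary~\ref{cor:fields} takes the place of the counts of quartic and quintic fields used in \cite{Bha}. Theorem~\ref{thm:curves} is proved in \S\ref{sec:curves}.

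\section{Lattices and ramification}\label{sec:prelim}

\subsection{Lattice points}
\begin{lemma}\label{lem:coset}
Let $\fa$ be a fractional ideal of $k$ and $T>0$. A coset of $\fa$ in $k$ contains $O(T/\Nm\fa+1)$ elements $a$ with $\|a\|^d\leq T$.
\end{lemma}
\begin{proof}
Distinct elements $a,a'$ of the coset satisfy $\|a-a'\|^d\geq\Nm\fa$. Now compare volumes in $k\otimes\R$.
\end{proof}

For a proper finite extension $K/k$ and $\theta\in K$, put
\[
\lambda(K)=\min_{\alpha\in\O_K\setminus k}\|\alpha\|^d,\qquad
M_K(\theta)=\prod_{\tau:K\to\C}\max(1,|\tau\theta|).
\]
Part (1) of the next lemma is the basis of \cite{Sch}. Part (3) plays the r\^ole that a bound of Lemke Oliver--Thorne \cite{LT1} plays in \cite{Bha}.

\begin{lemma}\label{lem:minima}
Let $K/k$ have degree $m$, where $2\leq m\leq n$, and let $B\geq 2$. Then, uniformly in $K$,
\begin{enumerate}
\item $\lambda(K)^{2m-2}\ll D_K$;
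\item $\#\{\theta\in\O_K:\|\theta\|^d\leq B\}\ll B\,(B/\lambda(K)+1)^{m-1}$;
\item $\#\{\theta\in\O_K:M_K(\theta)\leq B\}\ll B^\eps\big(BD_K^{-1/2}+B^{1-1/m}\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lattice $\O_K\subset K\otimes\R$ has rank $dm$ and covolume $\asymp D_K^{1/2}$. Let $s_1\leq\dots\leq s_{dm}$ be its successive minima with respect to a symmetric convex body of volume $V$. Then $\prod_i s_i\asymp D_K^{1/2}/V$ by Minkowski's second theorem, and the body contains $\ll\prod_i(1+1/s_i)$ lattice points \cite{BHW}.

For the unit ball of $\|\cdot\|$ we have $s_1\geq 1$. Also $s_{d+1}\geq\lambda(K)^{1/d}$, since $\O_k$ has rank $d$. This gives (1), and dilating the ball by $B^{1/d}$ gives (2).

The set in (3) is covered by $O((\log B)^{dm})$ boxes $\{|\tau\theta|\leq T_\tau\text{ for all }\tau\}$, where the $T_\tau=T_{\bar\tau}\geq1$ are powers of $2$ with product $T\ll B$. Take such a box as the convex body. A non-zero integer has norm at least $1$ in absolute value, so $s_1\geq T^{-1/dm}$. If the lattice points of the box span $K$ over $k$, then multiplying them by an integral basis of $\O_k$ shows that $s_{dm}\ll1$. Their number is then $\ll\prod_i s_i^{-1}\ll TD_K^{-1/2}$. Otherwise $s_i>1$ for $i>d(m-1)$, and their number is $\ll T^{1-1/m}$.
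\end{proof}

\subsection{Special polynomials}
\begin{definition}
A monic polynomial $f\in\O_k[x]$ of degree $n$ is \emph{special} if it is irreducible and $G_f$ is a primitive proper subgroup of $S_n$. We then also call the field $K_f=k[x]/(f)$ special.
\end{definition}

A special extension has no intermediate fields. By Jordan's theorem \cite[Thm.~3.3A]{DM}, its Galois group contains no transposition. For special $f$, let $\fd_f$ be the part of the discriminant of $K_f/k$ coprime to $n!$, and let $\fc_f$ be the radical of $\fd_f$. The exponents in the discriminant of the primes dividing $n!$ are bounded, so $\Nm\fd_f\asymp D_{K_f}$.

For a field $F$ and $1\leq j\leq n-1$, let $Z_j(F)$ be the set of monic polynomials of degree $n$ over $F$ with at most $n-j$ distinct roots in $\bar F$. We call an ideal $\fd=\prod\fp^{j_\fp}$ \emph{admissible} if it is coprime to $n!$ and $2\leq j_\fp\leq n-1$ for all $\fp\mid\fd$. In this case we let $Z(\fd)$ be the set of monic $f\in\O_k[x]$ of degree $n$ with $f\bmod\fp\in Z_{j_\fp}(\F_\fp)$ for all $\fp\mid\fd$.

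\begin{lemma}\label{lem:ramified}
If $f$ is special, then $\fd_f$ is admissible and $f\in Z(\fd_f)$.
\end{lemma}
\begin{proof}
Let $\fp\mid\fd_f$. An inertia group at $\fp$ is tame, hence cyclic, and it has $n-v_\fp(\fd_f)$ orbits on the roots of $f$. Its generator is not a transposition, so $v_\fp(\fd_f)\geq2$. Roots in the same orbit have the same reduction.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $F$ be a field of characteristic greater than $n$. There are $O(1)$ elements of $Z_j(F)$ with given coefficients $a_1,\dots,a_{n-j}$.
\end{lemma}
\begin{proof}
Put $r=n-j$. An element of $Z_j(F)$ can be written as $\prod_{i=1}^r(x-\alpha_i)^{m_i}$, with $m_i\geq1$ and the $\alpha_i\in\bar F$ not necessarily distinct. Fix the $m_i$. By Newton's identities, $a_1,\dots,a_r$ determine the sums $\sum_i m_i\alpha_i^s$ for $1\leq s\leq r$. These $r$ forms vanish simultaneously only at the origin. Indeed, one may group together equal non-zero $\alpha_i$ and use the Vandermonde determinant, since no non-empty subsum of the $m_i$ vanishes in $F$. Our equations therefore have no solution at infinity, and so have at most $r!$ solutions by B\'ezout's theorem.
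\end{proof}

\subsection{The double discriminant}
Write $f_0=f-a_n$, and let $\beta_1,\dots,\beta_{n-1}$ be the roots of $f'$, listed with multiplicity. The \emph{critical values} of $f_0$ are the $f_0(\beta_i)$, and
\[
\disc_x(f_0+t)=\pm n^n\prod_{i=1}^{n-1}(t+f_0(\beta_i)).
\]
As in \cite{Bha}, we define
\[
R=\disc_t\disc_x(f_0+t)\in\Z[a_1,\dots,a_{n-1}].
\]
In characteristic $0$ or greater than $n$, it vanishes exactly when two critical values coincide.

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item The leading coefficient of $R$, as a polynomial in $a_{n-1}$, is a non-zero integer.
\item If $f$ is special, then $\fc_f$ divides $R(f)$.
\item Fix $a_1,\dots,a_{n-1}\in\O_k$, and let $\fp\nmid n!\,R(f)$ have norm $q$. Then the values of $a_n$ for which $f$ is special avoid at least $q/(2(n-2)!)-O(q^{1/2})$ residue classes modulo $\fp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $a_i$ weight $i$. Then $R$ is weighted homogeneous. It does not vanish at $x^n+x$, whose critical values $(1-1/n)\beta_i$ are distinct. This proves (1).

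If $\fp\mid\fc_f$, then the greatest common divisor of $f$ and $f'$ modulo $\fp$ has degree at least $2$ by Lemma~\ref{lem:ramified}. So two critical values of $f_0\bmod\fp$ are equal to $-a_n$, which proves (2).

In (3), the polynomial $f_0\bmod\fp$ has $n-1$ distinct critical values, that is, it is a Morse polynomial. Hence $f_0+t$ has Galois group $S_n$ over $\bar\F_\fp(t)$ \cite[\S4.4]{SerreTopics}. Its splitting field is tamely ramified over at most $n$ points, so has bounded genus. By the Chebotarev density theorem for function fields \cite[Prop.~6.4.8]{FJ}, there are $q/(2(n-2)!)+O(q^{1/2})$ values $t\in\F_\fp$ for which $f_0+t$ is the product of an irreducible quadratic and $n-2$ distinct linear factors. If $a_n$ reduces to such a value, then a Frobenius element at $\fp$ is a transposition in $G_f$.
\end{proof}

\section{A sieve in lopsided boxes}\label{sec:sieve}
In this section we count the special polynomials in $\cW(B)$ which define a field of large discriminant. Note that there are $\asymp B^{\rho-1}$ choices for $(a_1,\dots,a_{n-1})$.

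\begin{theorem}\label{thm:sieve}
Let $\kappa>0$ and $B\geq2$. Then
\[
\#\{f\in\cW(B):f\text{ is special and }\Nm\fd_f\geq\kappa B^{2n-2}\}\ll_\kappa B^{\rho-1/2+\eps},
\]
unless $n=3$ and $\sqrt{-3}\in k$, in which case the bound is $O_\kappa(B^\rho)$.
\end{theorem}

We write $\cW_m(B)$ for the analogue of $\cW(B)$ in degree $m$. The roots $\theta$ of an element of $\cW_m(B)$ satisfy $\|\theta\|^d\ll B$. Conversely, a monic polynomial of degree $m$ over $\O_k$ whose roots satisfy this bound lies in $\cW_m(cB)$. In particular, the elements of $\cW(B)$ have altogether $O(B^{m(m+1)/2})$ monic factors of degree $m$ over $k$. We first dispose of the polynomials with $R(f)=0$.

\begin{lemma}\label{lem:degenerate}
The number of special $f\in\cW(B)$ with $R(f)=0$ is $O(B^{\rho-1})$, unless $n=3$ and $\sqrt{-3}\in k$, in which case it is $O(B^\rho)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:R}(1), the equation $R(f)=0$ leaves $O(1)$ choices for $a_{n-1}$. This gives the bound $O(B^\rho)$ in all cases. If $n=3$, then $R(f)=0$ forces $f=(x-r)^3+s$ with $r,s\in k$. The discriminant is $-27s^2$, so $f$ can be special only if $\sqrt{-3}\in k$.

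Let $n\geq 4$. There are $O(B^n)$ choices for $a_n$, so it suffices to show that there are $O(B^{n(n-3)/2})$ choices for $f_0$.

Suppose first that exactly one number $v$ occurs more than once among the critical values of $f_0$. Then $v\in k$. The $n\beta_i$ are algebraic integers with $\|\beta_i\|^d\ll B$, so
\[
h(x)=n^n\big(f_0(x/n)-v\big)
\]
lies in $\cW(cB)$. It determines $f_0$. As $\gcd(h,h')$ has degree at least $2$, the polynomial $h$ is divisible over $k$ either by the cube of a linear polynomial, or by the square of a polynomial of degree $m$ with $2\leq m\leq n/2$. The number of such $h$ is $O(B^e)$, where respectively
\[
e=1+\frac{(n-3)(n-2)}2\qquad\text{or}\qquad e=\frac{m(m+1)}2+\frac{(n-2m)(n-2m+1)}2.
\]
The first exponent is at most $n(n-3)/2$ for $n\geq4$. The second is convex in $m$, and evaluating it at $m=2$ and $m=n/2$ shows that it is at most $n(n-3)/2$ for $n\geq5$. For $n=4$ the second case does not occur. Indeed, $f$ would be a composite of two quadratic polynomials, and hence not special.

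Suppose now that at least two numbers occur more than once, so that there are at most $n-3$ distinct critical values. Consider the Lyashko--Looijenga map $\A^n\to\A^n$, which sends $f$ to $a_1$ together with the coefficients of $\prod_i(t-f(\beta_i))$. If all the $f(\beta_i)$ vanish, then $f$ is a power of a linear polynomial. So the fibre over the origin is the single point $x^n$. The components of the map are weighted homogeneous, and therefore the map is finite. It follows that the $f$ with at most $n-3$ distinct critical values form a variety of dimension at most $n-2$. This variety is invariant under changing $a_n$, so the corresponding $f_0$ form a variety of dimension at most $n-3$. Thus $(a_1,\dots,a_{n-2})$ lies on a fixed hypersurface, which leaves $O(B^{(n-1)(n-2)/2-1})=O(B^{n(n-3)/2})$ choices. Finally, there are $O(1)$ choices for $a_{n-1}$.
\end{proof}

We use the following special case of the large sieve over number fields \cite[\S12.1]{SerreMW}. Let $L\geq1$, let $Y\subseteq\O_k(L)$, and let $S$ be a set of primes of norm at most $L^{1/2}$. If $Y$ avoids at least $\delta\,\Nm\fp$ classes modulo each $\fp\in S$, then
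\begin{equation}\label{eq:large}
\#Y\ll\frac{L}{1+\delta\,\#S}.
\end{equation}

\begin{lemma}\label{lem:line}
Fix $a_i\in\O_k(B^i)$ for $1\leq i\leq n-1$, with $R(f)\neq0$, and fix an ideal $\fc$. The number of $a_n\in\O_k(B^n)$ for which $f$ is special with $\fc_f=\fc$ is
\[
\ll B^\eps\left(\frac{B^n}{\Nm\fc}+1\right)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume that $\fc$ divides $R(f)$, whose norm is $B^{O(1)}$. By Lemmas~\ref{lem:ramified} and~\ref{lem:finite}, $a_n$ lies in one of $O(B^\eps)$ classes modulo $\fc$. Fix one of these, and an element $a^*\in\O_k(B^n)$ in it. By Lemma~\ref{lem:coset} we may assume that $\Nm\fc\leq B^n$.

By Minkowski's theorem there is a non-zero $\gamma\in\fc^{-1}$ with $\|\gamma\|^d\ll1/\Nm\fc$. The map $a_n\mapsto\gamma(a_n-a^*)$ sends the elements to be counted injectively into $\O_k(L)$, for some $L\geq1$ with $L\asymp B^n/\Nm\fc$. The integral ideal $\gamma\fc$ has bounded norm. So if $\fp\nmid R(f)$ and $\Nm\fp$ exceeds a suitable constant, then $\gamma$ is a unit at $\fp$, and by Lemma~\ref{lem:R}(3) the image avoids $\gg\Nm\fp$ classes modulo $\fp$.

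Let $S$ be the set of these primes with norm at most $L^{1/2}$. Only $O(\log B)$ primes have been excluded, so the prime ideal theorem gives $1+\#S\gg L^{1/2}B^{-\eps}$. Now apply \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
By Lemma~\ref{lem:degenerate}, it suffices to prove the bound $O_\kappa(B^{\rho-1/2+\eps})$ for the polynomials with $R(f)\neq0$.

First consider those with $\Nm\fc_f>B^{n-1}$. Once $a_1,\dots,a_{n-1}$ are chosen, Lemma~\ref{lem:R}(2) leaves $O(B^\eps)$ possibilities for $\fc_f$. For each of them, Lemma~\ref{lem:line} leaves $O(B^{1/2+\eps})$ possibilities for $a_n$. The total is $O(B^{\rho-1/2+\eps})$.

Now fix an admissible ideal $\fd$ with $\Nm\fd\geq\kappa B^{2n-2}$, whose radical $\fc$ has norm $C\leq B^{n-1}$. We count the $f$ with $\fd_f=\fd$. Let $\fm_j$ be the product of the primes $\fp$ with $\fp^j\mid\fd$, and put $C_j=\Nm\fm_j$. Thus
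\[
C=C_2\geq C_3\geq\dots\geq C_n=1,\qquad \Nm\fd=C^2\prod_{j=3}^{n-1}C_j.
\]
Choose $a_1,\dots,a_{n-1}$ in this order. By Lemmas~\ref{lem:ramified} and~\ref{lem:finite}, the coefficients $a_1,\dots,a_{n-j}$ confine $a_{n+1-j}$ to $O(B^\eps)$ classes modulo $\fm_j$. By Lemmas~\ref{lem:coset} and~\ref{lem:line}, the number of $f$ with $\fd_f=\fd$ is therefore
\begin{equation}\label{eq:fixed}
\ll B^\eps\left(\frac{B^n}{C}\right)^{1/2}\prod_{j=2}^{n}\left(\frac{B^{n+1-j}}{C_j}+1\right)
\ll\frac{B^{\rho-1+n/2+\eps}}{CU},
\end{equation}
where
\[
U=C^{1/2}\prod_{j=3}^{n-1}\min\big(C_j,B^{n+1-j}\big).
\]

We claim that $U\gg_\kappa B^{(n-1)/2}$. If $C_j\leq B^{n+1-j}$ for all $3\leq j\leq n-1$, then $U\geq(\Nm\fd)^{1/4}$ and the claim holds. Otherwise $C_j>B^{n+1-j}$ for some such $j$. Then each of the factors of $U$ with index $3,\dots,j$ is at least $B^{n+1-j}$, whence
\[
U\geq B^{(j-2)(n+1-j)}\geq B^{n-2}\geq B^{(n-1)/2}.
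\]
So \eqref{eq:fixed} is $O_\kappa(B^{\rho-1/2+\eps}/C)$. Each $\fc$ is the radical of $O(B^\eps)$ admissible ideals, and $\sum_{\Nm\fc\leq B^{n-1}}1/\Nm\fc\ll\log B$. Summing over $\fd$ completes the proof.
\end{proof}

\section{Polynomials of bounded weighted height}\label{sec:weighted}

\subsection{Primitive groups}
The hypothesis on the discriminant in Theorem~\ref{thm:sieve} is automatic for a smallest generator of a field. This allows us to remove it.

\begin{lemma}\label{lem:lambda}
Let $L\geq1$. The number of special extensions $K$ with $L/2<\lambda(K)\leq L$ is $O(L^{\rho-3/2+\eps})$, unless $n=3$ and $\sqrt{-3}\in k$, in which case it is $O(L^{\rho-1})$.
\end{lemma}
\begin{proof}
Choose $\alpha\in\O_K\setminus k$ with $\|\alpha\|^d\leq L$. For $t\in\O_k(L)$ the element $\alpha+t$ generates $K$, and its minimal polynomial $f$ lies in $\cW(cL)$. These $\gg L$ polynomials are distinct, as their traces are. They satisfy $\Nm\fd_f\gg L^{2n-2}$ by Lemma~\ref{lem:minima}(1). Non-isomorphic fields give different polynomials, so the result follows from Theorem~\ref{thm:sieve}.
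\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
By Lemma~\ref{lem:minima}(1), the fields in question have $\lambda(K)\ll D^{1/(2n-2)}$. Sum Lemma~\ref{lem:lambda} over the powers $L$ of $2$ in this range, and note that $\frac{\rho-3/2}{2n-2}=\frac n4-\frac1{4n-4}$.
\end{proof}

\begin{lemma}\label{lem:special}
The number of special $f\in\cW(B)$ is $O(B^{\rho-1/2+\eps})$, unless $n=3$ and $\sqrt{-3}\in k$, in which case it is $O(B^\rho)$.
\end{lemma}
\begin{proof}
Such an $f$ is the minimal polynomial of some $\theta\in\O_{K_f}$ with $\|\theta\|^d\ll B$. In particular $\lambda(K_f)\ll B$. By Lemma~\ref{lem:minima}(2), a field with $L/2<\lambda(K)\leq L\ll B$ arises from $O(B^nL^{1-n})$ polynomials. Outside the excluded case, Lemma~\ref{lem:lambda} therefore gives the bound
\[
B^n\sum_{L=2^i\ll B}L^{\rho-n-1/2+\eps}\ll B^{\rho-1/2+\eps},
\]
since $\rho\geq n+1$. In the excluded case it gives $B^n\sum_L L^{\rho-n}\ll B^\rho$.
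\end{proof}

\subsection{Intransitive and imprimitive groups}
\begin{lemma}\label{lem:reducible}
There is $c_{k,n}>0$ such that $c_{k,n}B^\rho+O(B^{\rho-1/d})$ elements of $\cW(B)$ have a root in $k$. There are $O(B^{\rho-1})$ other reducible elements.
\end{lemma}
\begin{proof}
The number of $f\in\cW(B)$ with a factor of degree $m$ is
\[
\ll B^{m(m+1)/2+(n-m)(n-m+1)/2}=B^{\rho+n-1-m(n-m)}.
\]
This is $O(B^{\rho-1})$ for $2\leq m\leq n-2$. Similarly, the number with two linear factors is $\ll B^{2+(n-1)(n-2)/2}\leq B^{\rho-1}$. So it suffices to count the $(r,b_1,\dots,b_{n-1})\in\O_k^n$ with
\[
(x-r)(x^{n-1}+b_1x^{n-2}+\dots+b_{n-1})\in\cW(B).
\]
For $B=1$, the inequalities defining $\cW(B)$ cut out a compact semialgebraic neighbourhood of the origin in $(k\otimes\R)^n$. The region for general $B$ is obtained from it by multiplying $r$ by $B^{1/d}$ and $b_i$ by $B^{i/d}$. Its volume is a constant multiple of $B^\rho$. In the coordinates given by an integral basis of $\O_k$, its projections to proper coordinate subspaces have volume $O(B^{\rho-1/d})$. The result follows from Davenport's lemma \cite{Dav}.
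\end{proof}

Suppose that $f$ is irreducible and $G_f$ is imprimitive. We count such polynomials through their subfields, as in Widmer \cite{Wid}. Let $\theta\in\bar k$ be a root of $f$, and let $F$ be minimal with $k\subsetneq F\subsetneq k(\theta)$. Put $a=[F:k]$ and $b=n/a$, so that $a,b\geq2$. Let
\begin{equation}\label{eq:h}
h=x^b+u_1x^{b-1}+\dots+u_b\in\O_F[x]
\end{equation}
be the minimal polynomial of $\theta$ over $F$. Then $f=N_{F/k}(h)$. Some $u_j$ lies outside $k$, and by minimality any such $u_j$ generates $F$.

\begin{lemma}\label{lem:imprimitive}
The number of irreducible $f\in\cW(B)$ with $G_f$ imprimitive is $O(B^\rho)$ if $n=4$, and $O(B^{\rho-1})$ otherwise.
\end{lemma}
\begin{proof}
In \eqref{eq:h} we have $\|u_i\|^d\ll B^i$. Let $j$ be least with $u_j\notin k$. There are $O(B^{j(j-1)/2})$ choices for $u_1,\dots,u_{j-1}$. The minimal polynomial of $u_j$ lies in $\cW_a(cB^j)$, so there are $O(B^{ja(a+1)/2})$ choices for $u_j$, and these determine $F$. For $i>j$ there are then $O(B^{ai})$ choices for $u_i$, by Lemma~\ref{lem:minima}(2). The exponents add up to
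\[
e=\frac{n(b+1)}2+\frac{(a-1)j(a+1-j)}2.
\]
If $n=4$, then $e=7=\rho$ for both $j=1$ and $j=2$. Otherwise $n\geq6$. As $j(a+1-j)\leq ba=n$ and $a+b\leq n/2+2$, we obtain
\[
e\leq\frac{n(a+b)}2\leq\frac{n^2}4+n\leq\frac{n(n-1)}2=\rho-1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weighted}}
A polynomial with $G_f\neq S_n$ is reducible, or irreducible with imprimitive group, or special. So Lemmas~\ref{lem:special}, \ref{lem:reducible} and~\ref{lem:imprimitive} give the order of magnitude and part (1).

For (2), fix a prime $\fp$ and a small constant $\delta>0$. If $n=3$ and $\sqrt{-3}\in k$, take
\[
f=(x-r)^3+s,\qquad r\in\O_k(\delta B),\quad s\in\O_k(\delta B^3),\quad v_\fp(s)=1.
\]
This gives $\gg B^4$ irreducible elements of $\cW(B)$, all with cyclic Galois group. If $n=4$, take
\[
f=(x^2+rx)^2+s(x^2+rx)+t,
\]
where $r\in\O_k(\delta B)$, $s\in\O_k(\delta B^2)$ and $t\in\O_k(\delta B^4)$ lie in $\fp$, and $t\notin\fp^2$. This gives $\gg B^7$ elements of $\cW(B)$. They are irreducible by Eisenstein's criterion, and $K_f$ has a quadratic subextension. \qed

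\section{Polynomials of bounded na\"ive height}\label{sec:box}
In this section we prove Theorem~\ref{thm:box}. The lower bound comes from the polynomials with $a_n=0$.

\subsection{Intransitive and imprimitive groups}
Let $M(h)$ denote the Mahler measure of a monic complex polynomial $h$. It is multiplicative and at least $1$. In bounded degree it is comparable to the largest absolute value of a coefficient. In particular $M(\sigma f)\ll B^{1/d}$ for all $f\in\cP(B)$ and all $\sigma:k\to\C$.

\begin{lemma}\label{lem:nonspecial}
There are $O(B^{n-1})$ polynomials $f\in\cP(B)$ which are reducible or have imprimitive Galois group.
\end{lemma}
\begin{proof}
Suppose that $f=h_1h_2$, with $h_1$ monic of degree $m$ and $1\leq m\leq n/2$. Define integers $t_\sigma\geq0$ by $2^{t_\sigma}\leq M(\sigma h_1)<2^{t_\sigma+1}$, and put $T=\prod_\sigma2^{t_\sigma}$. Then $1\leq M(\sigma h_2)\ll B^{1/d}2^{-t_\sigma}$. A box $\{|\sigma a|\leq T_\sigma\}$ with all $T_\sigma\gg1$ contains $O(\prod_\sigma T_\sigma)$ elements of $\O_k$. So for given $(t_\sigma)$ the number of pairs $(h_1,h_2)$ is $O(T^m(B/T)^{n-m})$. The sum over $(t_\sigma)$ is $O(B^{n-m})$ if $m<n/2$, and $O(B^{n/2}(\log B)^d)$ if $m=n/2$. Both are $O(B^{n-1})$.

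Now suppose that $f$ is irreducible with imprimitive group, and use the notation of \eqref{eq:h}. For each embedding $\tau$ of $F$ we have $|\tau u_i|\ll M(\tau h)$, and $\prod_{\tau\mid\sigma}M(\tau h)=M(\sigma f)$. Hence $M_F(u_i)\ll B$, and the characteristic polynomial of $u_i$ over $k$ has coefficients in $\O_k(cB)$. So there are $O(B^a)$ choices for a coefficient which generates $F$. By Lemma~\ref{lem:minima}(3) there are then $O(B^{1+\eps})$ choices for each other coefficient. The total is $O(B^{a+b-1+\eps})$, which suffices unless $a=b=2$.

Let $a=b=2$. By Schmidt's bound \cite{Sch} there are $O(B^{1/2})$ quadratic extensions with $D_F\leq B^{1/2}$, and each contributes $O(B^{2+\eps})$ polynomials. If $D_F>B^{1/2}$, then after the $O(B^2)$ choices for a generating coefficient, Lemma~\ref{lem:minima}(3) leaves $O(B^{3/4+\eps})$ choices for the other one. The total is $O(B^{11/4+\eps})$, which is $O(B^3)$.
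\end{proof}

\subsection{Equidistribution}
Put $\eta=1/(4n^2)$. The next lemma is a number field version of Bhargava's Fourier estimate \cite[\S4]{Bha}.

\begin{lemma}\label{lem:fourier}
Let $\fd$ be an admissible ideal whose radical $\fc$ satisfies $\Nm\fc\leq B^{1+2\eta}$. Then
\[
\#\big(\cP(B)\cap Z(\fd)\big)\ll\frac{B^{n+\eps}}{\Nm\fd}.
\]
\end{lemma}
\begin{proof}
Let $\fp^j$ exactly divide $\fd$ and put $q=\Nm\fp$. By Lemma~\ref{lem:finite} we have $\#Z_j(\F_\fp)\ll q^{n-j}$. Let $\psi$ be a non-trivial additive character of $\F_\fp$, and let $\ell(f)=\sum_i m_ia_i$ be a non-zero linear form over $\F_\fp$. The coefficient of $x^{n-i}$ in $f(x+t)$ is a polynomial in $t$ with leading term $\binom ni t^i$. As $\fp\nmid n!$, the polynomial $\ell(f(x+t))$ has degree between $1$ and $n$ in $t$. The set $Z_j(\F_\fp)$ is invariant under translation of $x$, so Weil's bound gives
\begin{equation}\label{eq:weil}
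\sum_{f\in Z_j(\F_\fp)}\psi(\ell(f))
=\frac1q\sum_{f\in Z_j(\F_\fp)}\sum_{t\in\F_\fp}\psi\big(\ell(f(x+t))\big)\ll q^{n-j-1/2}.
\end{equation}

Let $\Phi$ be the indicator function of $Z(\fd)$ on $(\O_k/\fc)^n$, and let $\mathfrak{D}$ be the different of $k$. For $\xi\in(\fc^{-1}\mathfrak{D}^{-1})^n$, let $\widehat\Phi(\xi)$ be the mean value of $\Phi(a)\exp(2\pi i\Tr_{k/\Q}(\xi\cdot a))$. Let $\fq$ be the divisor of $\fc$ of least norm with $\xi\in(\fq^{-1}\mathfrak{D}^{-1})^n$. The character defined by $\xi$ is non-trivial exactly at the primes dividing $\fq$. By \eqref{eq:weil} and the Chinese remainder theorem,
\[
\widehat\Phi(\xi)\ll B^\eps(\Nm\fd)^{-1}(\Nm\fq)^{-1/2}.
\]
Fix a non-negative Schwartz function $\phi$ on $k\otimes\R$ which is at least $1$ on the unit ball and has compactly supported Fourier transform. Poisson summation gives
\[
\#\big(\cP(B)\cap Z(\fd)\big)\leq\sum_{a\in\O_k^n}\Phi(a)\prod_{i=1}^n\phi(a_i/B^{1/d})
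\ll B^n\sum_{\substack{\xi\in(\fc^{-1}\mathfrak{D}^{-1})^n\\ \|\xi_i\|^d\ll1/B}}|\widehat\Phi(\xi)|.
\]
By Lemma~\ref{lem:coset}, this is
\[
\ll\frac{B^{n+\eps}}{\Nm\fd}\sum_{\fq\mid\fc}\left(\frac{\Nm\fq}B+1\right)^n(\Nm\fq)^{-1/2}.
\]
The terms with $\Nm\fq\leq B$ are $O(1)$. The others are $O(B^{2n\eta-1/2})$, which is also $O(1)$. There are $O(B^\eps)$ terms.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}
By Lemma~\ref{lem:nonspecial}, it remains to show that $\cP(B)$ contains $O(B^{n-1})$ special polynomials. We divide them into three classes, following \cite[\S5]{Bha}.

\smallskip
\emph{Class 1: $\Nm\fd_f\leq B^{2+2\eta}$.} The number of special extensions with $D_K\leq D$ is $O(D^{(n-2)/2+\eps})$. For $n\geq4$ this follows from Corollary~\ref{cor:fields}. For $n=3$ it follows from class field theory: a cyclic cubic extension of conductor $\mathfrak f$ has discriminant $\mathfrak f^2$, and there are $O(3^{\omega(\mathfrak f)})$ such extensions.

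A root $\theta$ of $f$ satisfies $M_{K_f}(\theta)=\prod_\sigma M(\sigma f)\ll B$. By Lemma~\ref{lem:minima}(3), the number of polynomials in this class is therefore
\[
\ll B^\eps\sum_{D=2^i\ll B^{2+2\eta}}D^{\frac{n-2}2}\big(BD^{-1/2}+B^{1-1/n}\big)
\ll B^{n-1-1/n+(n-2)\eta+\eps}.
\]
This is $O(B^{n-1})$, as $(n-2)\eta<1/n$.

\smallskip
\emph{Class 2: $f\in Z(\fd)$ for some admissible $\fd$ with $\Nm\fd>B^{2+2\eta}$, whose radical has norm at most $B^{1+2\eta}$.} Admissible ideals are squarefull, so $O(Y^{1/2})$ of them have norm at most $Y$. By Lemma~\ref{lem:fourier}, the number of polynomials in this class is
\[
\ll B^{n+\eps}\sum_{\substack{\fd\text{ admissible}\\ \Nm\fd>B^{2+2\eta}}}\frac1{\Nm\fd}\ll B^{n-1-\eta+\eps}.
\]

\smallskip
\emph{Class 3: all other special $f$.} Here $\Nm\fc_f>B^{1+2\eta}$, for otherwise $f$ would lie in Class 2 with $\fd=\fd_f$. Moreover, $\fc_f$ has no divisor $\fc$ with $B^{1+\eta}<\Nm\fc\leq B^{1+2\eta}$, for otherwise $f$ would lie in Class 2 with $\fd=\fc^2$. Let $\fc'$ be the product of the primes dividing $\fc_f$ whose norm exceeds $B^\eta$. Then $\Nm\fc'>B^{1+\eta}$. Indeed, if this failed, then multiplying $\fc'$ by the remaining primes of $\fc_f$ one at a time would produce a divisor in the forbidden range.

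By Lemma~\ref{lem:R}(1), there are $O(B^{n-1})$ elements of $\cP(B)$ with $R(f)=0$. So fix $a_1,\dots,a_{n-1}$ with $R(f)\neq0$. The norm of $R(f)$ is $B^{O(1)}$, so $R(f)$ has $O(1)$ prime divisors of norm exceeding $B^\eta$. By Lemma~\ref{lem:R}(2) there are $O(1)$ choices for $\fc'$, each with $O(1)$ prime factors. By Lemmas~\ref{lem:ramified} and~\ref{lem:finite}, $a_n$ lies in $O(1)$ classes modulo $\fc'$. Each of these contains $O(1)$ elements of $\O_k(B)$, by Lemma~\ref{lem:coset}. Hence Class 3 also has $O(B^{n-1})$ elements. \qed

\section{Two-torsion on hyperelliptic Jacobians}\label{sec:curves}

\subsection{Heights}
Let $\mathbf w=(w_1,\dots,w_r)$ be a vector of positive integers. The $k$-points of $\P(\mathbf w)$, up to isomorphism, are the non-zero vectors $\mathbf x\in k^r$ modulo $(x_i)\sim(\mu^{w_i}x_i)$ for $\mu\in k^\times$. The height of such a point is
\[
H(\mathbf x)=\prod_\fp(\Nm\fp)^{-\min_i\lfloor v_\fp(x_i)/w_i\rfloor}\prod_{\sigma:k\to\C}\max_i|\sigma x_i|^{1/w_i}.
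\]
There are $\asymp B^{w_1+\dots+w_r}$ points of height at most $B$ \cite{BM}. A non-zero vector with
\begin{equation}\label{eq:rep}
x_i\in\O_k\big((cB)^{w_i}\big)\quad\text{for all }i
\end{equation}
has height $O(B)$. Conversely, every point of height at most $B$ has a representative satisfying \eqref{eq:rep}, as in Chan--Loughran--Rome \cite[\S3]{CLR}. Namely, one first scales $\mathbf x$ so that the ideal $\prod_\fp\fp^{\min_i\lfloor v_\fp(x_i)/w_i\rfloor}$ lies in a fixed set of integral representatives for the class group. By Dirichlet's unit theorem, one may then scale by a unit so that the $d$ archimedean factors of $H(\mathbf x)$ are comparable.

\subsection{Proof of Theorem~\ref{thm:curves}}
Let $n=2g+1\geq5$, so that $2(\rho-1)=4g^2+2g$. By \eqref{eq:rep}, a curve of height at most $B$ has an equation $y^2=f(x)$ with $f\in\cW(cB^2)$ and $a_1=0$. The translates $f(x+t)$ with $t\in\O_k(B^2)$ lie in $\cW(cB^2)$, after enlarging $c$. They have the same Galois group as $f$, and have a root in $k$ exactly when $f$ does. Since $a_1=0$, different pairs $(f,t)$ give different translates. By Theorem~\ref{thm:weighted}, the number of curves with $G_f\neq S_n$ is therefore $O(B^{2\rho-2})$, and $f$ has a root in $k$ for all but $O(B^{2\rho-3+\eps})$ of them. Such a root gives a second rational Weierstrass point.

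For the lower bound, consider the map
\[
(b_1,\dots,b_{2g})\longmapsto f=(x-b_1)(x^{2g}+b_1x^{2g-1}+\dots+b_{2g}).
\]
It induces a map $\P(2,4,\dots,4g)(k)\to\P(4,6,\dots,4g+2)(k)$. A point of a fibre is determined by the choice of a root of $f$, so the fibres have at most $n$ elements. The source has $\asymp B^{4g^2+2g}$ points of height at most $B$, and by \eqref{eq:rep} their images have height $O(B)$. The points for which $f$ has a repeated root have representatives \eqref{eq:rep} on a fixed hypersurface, so their number is $O(B^{4g^2+2g-2})$. The remaining points give $\gg B^{4g^2+2g}$ curves of height $O(B)$ with $G_f\neq S_n$. \qed

\end{document}
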